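\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\tG}{\widetilde G}
\newcommand{\tM}{\widetilde M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\bH}{\mathbf H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fz}{\mathfrak z}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\spe}{\mathrm{sp}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Local factors for covering groups]{Local factors for covering groups \\ over function fields}
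\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove existence and uniqueness of a system of $\gamma$-factors, $L$-functions and $\varepsilon$-factors for Brylinski--Deligne covers of all connected reductive groups in characteristic $p$. The system is defined for every irreducible genuine representation and every representation of the $L$-group, and it extends the Langlands-Shahidi system of Lomel\'i. The main step is local-global compatibility, at every place, for the parameters of genuine cusp forms. We also prove the tempered $L$-function conjecture in this generality.
\end{abstract}

\maketitle

\section*{Introduction}

The main theorem of Lomel\'i \cite[Theorem~5.1]{Lo} constructs and characterizes Langlands-Shahidi local factors in characteristic $p$. It concerns a generic representation of a maximal Levi subgroup of a quasi-split group, and a constituent of the adjoint action on the dual unipotent radical. In this article we treat, for every $p$:
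\begin{enumerate}
\item an arbitrary connected reductive group $G$ and an arbitrary Brylinski--Deligne cover $\tG$ of it, or more generally a cover defined by an \'etale level;
\item an arbitrary representation $r$ of the $L$-group ${}^L\tG$;
\item an arbitrary irreducible genuine representation $\pi$.
\end{enumerate}
Our main result, Theorem~\ref{main}, attaches to these data a unique system of local factors
\[
 \gamma(s,\pi,r,\psi),\quad L(s,\pi,r),\quad \varepsilon(s,\pi,r,\psi).
\]
For every genuine cuspidal representation $\Pi$ over a function field they satisfy
\[
 L^S(s,\Pi,r)=\prod_{v\in S}\gamma(s,\Pi_v,r_v,\psi_v)\,L^S(1-s,\Pi,r^\vee).
\]

For linear groups, Genestier and V.~Lafforgue \cite{GeLa} obtained $\gamma$-factors for all $\pi$ and $r$, after earlier work of Gan and Lomel\'i \cite{GaLo}. Gan, Harris and Sawin \cite{GHS} proved that tempered representations have tempered parameters when $p>3$. For covers, Whittaker models are not unique. The local coefficient becomes a matrix, and the method of \cite{Sh,Lo} breaks down; see \cite{GSS}. Gao \cite{Gao} found partial Langlands-Shahidi $L$-functions in the constant terms of Eisenstein series on covers of split groups. Local factors have been constructed for covers of symplectic groups by Szpruch \cite{Sz}, in degree two, and by Kaplan \cite{Ka}. Over function fields, Zhao \cite{Zh}, following \cite[\S14]{LaV}, attached a global parameter $\sigma$ to a genuine cuspidal $\Pi$. This gives a functional equation, but its factor at a ramified place $v$ depends a priori on all of $\Pi$. We prove that it depends only on $\Pi_v$.

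Sections~\ref{s:covers}--\ref{s:exc} contain notation and global preliminaries. In Section~\ref{s:local} we show that excursion operators at $v$ come from the Bernstein center of $\tG(k_v)$. The strategy, which combines nearby cycles over a base of higher dimension with partial Frobenius morphisms, is that of Genestier and Lafforgue. Instead of their restricted shtukas we use formal uniformization, as Li-Huerta does for linear groups \cite{LH}, together with a theorem of Hansen and Scholze \cite{HS}. The new difficulty for a cover is that the sheaves on the stack of shtukas are defined by means of a global reciprocity law. Lemma~\ref{formal} shows that they are nevertheless local near the relevant points.

In Section~\ref{s:param}, Eisenstein series and the Chebotarev density theorem give compatibility with parabolic induction. An approximation by cusp forms then gives the tempered $L$-function conjecture. Section~\ref{s:main} contains the main theorem. Its uniqueness statement uses stability under ramified twists, an axiom which is not in Lomel\'i's list. We end by extending to covers his theorem that the Ramanujan Conjecture implies the Riemann Hypothesis. For recent progress on the Ramanujan Conjecture for linear groups, see \cite{OA}.

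\section{Covering groups}\label{s:covers}

All local and global fields have characteristic $p$. We fix $\ell\ne p$ and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. We also fix a finite cyclic group $A$ of order prime to $p$ and an injective character $\zeta$ of $A$. Representations and functions are smooth and genuine, that is, $A$ acts by $\zeta$. Parabolic induction ${\rm I}_P$ is normalized. We use the Bernstein center \cite{BeDe} and the Langlands classification \cite{BaJa} for finite central extensions.

\subsection{Local notation}\label{ss:local}
A \emph{cover} over a local or global field is a pair $\tG=(G,\mu)$. Here $G$ is connected reductive, and $\mu:BG\to B^4A(1)$ is an \'etale level, that is, a morphism of pointed \'etale stacks \cite{Zh}. Thus $\mu$ assigns to a $G$-torsor $\cE$ a $4$-cocycle $\mu(\cE)$ with values in $A(1)$. Over a local field $F$ it defines a central extension $\tG(F)$ of $G(F)$ by $A$, which splits uniquely over pro-$p$ subgroups and over unipotent radicals. Every Brylinski--Deligne cover arises in this way, and $A=1$ gives the linear groups.

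The $L$-group ${}^L\tG$ of Weissman \cite{We}, normalized as in \cite{Zh}, is an extension of the Galois group by the metaplectic dual group. It is obtained from a profinite extension of the Galois group by a finite central subgroup. A \emph{representation} $r$ of ${}^L\tG$ is required to be algebraic on the dual group and smooth on this profinite group. A Levi subgroup $M$ gives ${}^L\tM\subset{}^L\tG$. A rational character of $G$ gives a central cocharacter of ${}^L\tG$, so parameters can be twisted by unramified characters.

The twisted Satake equivalence \cite[Theorem~B]{Zh} attaches to $r$ a perverse sheaf $\mathcal S_r$ on the local Hecke stack, twisted by an $A$-gerbe. The stack, the gerbe and the equivalence are constructed from the formal neighbourhood of the diagonal. Over a completion $F$ of a global field they therefore depend only on $(F,\tG)$.

We call $(F,\tG)$ \emph{unramified} if it is given with an extension to a reductive group and an \'etale level over $\cO_F$. The spherical Hecke algebra is then the ring of invariant regular functions on the Frobenius coset. So a spherical $\pi$ has an unramified parameter $\phi_\pi$, compatibly with parabolic induction and unramified twists. It is bounded if $\pi$ occurs in a unitary principal series.

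\subsection{Global notation}
Let $k$ be a function field with constant field $\mathbb F_q$, and let $\tG$ be a cover over $k$. Let $[\tG]$ be the disjoint union of the spaces $G_\alpha(k)\backslash\tG(\mathbb A_k)$, for $\alpha\in\ker^1(k,G)$. The letter $\Xi$ denotes a central lattice in $\tG(\mathbb A_k)$ which is cocompact in the ad\`elic quotient of the center of $G$.

\begin{theorem}[{\cite[\S14]{LaV}, \cite[Theorem~A]{Zh}}]\label{zhao}
The space of cusp forms on $[\tG]/\Xi$ is a direct sum of $\tG(\mathbb A_k)$-modules $\mathfrak H_\sigma$, indexed by semisimple $\ell$-adic parameters $\sigma:{\rm Gal}(\bar k/k)\to{}^L\tG$. If $\Pi\subset\mathfrak H_\sigma$ is spherical at an unramified place $u$, then $\sigma$ is unramified at $u$, with semisimplification $\phi_{\Pi_u}$ there.
\end{theorem}

After an unramified twist, any cuspidal $\Pi$ is trivial on some $\Xi$. Hence it has a parameter $\sigma$ defined on the Weil group $W_k$. For $S$ large we have $L^S(s,\Pi,r)=L^S(s,r\circ\sigma)$.

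\section{Two local to global results}

A \emph{globalization} of $(F,\tG,r)$ consists of a cover and a representation of its $L$-group over a function field $k$, a place $v$, and an isomorphism of the data over $k_v$ with the given ones.

\begin{lemma}\label{glob}
There is a globalization over which a minimal parabolic pair of $G_F$, and all $F$-rational characters of standard Levi subgroups, are defined. It can be chosen to serve finitely many $r$ at once, and to be unramified at $v$ if $(F,\tG)$ is unramified.
\end{lemma}

\begin{proof}
Write $F=\kappa((t))$, and let $F^h$ be the henselization of $\kappa(t)$ at $t=0$. The fields $F^h$ and $F$ have the same Galois group, and the same $H^1$ with values in a smooth algebraic group \cite[Proposition~3.5.3]{GGM}. So the quasi-split inner form of $G$ descends to $F^h$, and so does the inner twist, with its minimal parabolic pair and its rational characters. The powers of $G$ have the same \'etale cohomology over the two fields. Hence $\mu$ descends, and with it ${}^L\tG$ and $r$. All these data are defined over a finite extension $k$ of $\kappa(t)$ inside $F^h$. In the unramified case the same argument applies over the valuation rings.
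\end{proof}

The next lemma is a form of the Poincar\'e series argument of \cite{GaLo,GeLa}.

\begin{lemma}\label{poincare}
Let $V$ be a finite set of places, $\tG_V$ the inverse image of $\prod_{v\in V}G(k_v)$, and $Q\subset\tG_V$ a compact set. For some $\Xi$, there is a $\tG_V$-equivariant map from $C_c^\infty(\tG_V)$ to the cusp forms on $G(k)\backslash\tG(\mathbb A_k)/\Xi$ which is an isometry on functions supported in $Q$. Consequently:
\begin{itemize}
\item[(i)] a Hecke operator at $v$ which annihilates all cusp forms is zero;
\item[(ii)] every supercuspidal representation of $\tG(k_v)$ has an unramified twist which is a component of a cuspidal representation.
\end{itemize}
\end{lemma}

\begin{proof}
Choose distinct places $u_1,u_2,u_3\notin V$, with $u_1$ unramified, and take $\Xi$ supported at $u_3$. Let $f^V$ be a non-zero compactly supported pure tensor outside $V$. Choose its factor at $u_1$ to be a matrix coefficient of a cuspidal representation of the finite reductive quotient, inflated and extended by zero. The integrals of this factor over all cosets of unipotent radicals of proper parabolic subgroups vanish. Therefore
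\[
 g\mapsto\sum_{x\in G(k)\Xi}(f\otimes f^V)(xg)
\]
is a cusp form for every $f\in C_c^\infty(\tG_V)$.

The group $G(k)\Xi$ is discrete. After shrinking $\Xi$, and then the support at $u_2$, the translates of $Q\cdot{\rm supp}(f^V)$ under this group are disjoint. Rescaling gives the isometry. Assertion (i) follows. For (ii), take $f\ne0$ in the Bernstein component of the given representation.
\end{proof}

For the globalizations of Lemma~\ref{glob}, every unramified character at $v$ extends globally. The twist in (ii) can then be removed.

\section{Excursion operators}\label{s:exc}

Let $X$ be the curve of $k$, and let $\cG$ be a parahoric model of $G$ over $X$. Fix $r$. Let $D$ be a finite set of places such that $\cG$, $\mu$ and $r$ are unramified on $U=X-D$. A \emph{level} is a group $\prod K_u$, where $K_u=\cG(\cO_u)$ for $u\in U$, and $K_u$ is a principal congruence subgroup of positive depth for $u\in D$. Let $\mathscr C$ be the space of compactly supported functions on $[\tG]$ of this level.

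Let $\Sht$ be the stack of shtukas $\varphi:\cE\dashrightarrow{}^\tau\cE$ with two legs $x_1,x_2\in U$ and with this level structure. The stacks $\Sht^{12}$ and $\Sht^{21}$ classify in addition a factorization of $\varphi$ into modifications at the two legs, in the indicated order.

\subsection{The gerbe}\label{ss:gerbe}
The gerbe on the Hecke stack is canonically trivial on these stacks \cite{Zh}. We need to write its trivialization in terms of residues.

Let $R$ be an $\mathbb F_q$-algebra, and let $P\subset X_R$ be, \'etale locally on $R$, a finite union of sections. The boundary and trace maps define a residue $\Res_P$. It goes from the cohomology of the punctured formal neighbourhood of $P$, with coefficients in $A(1)$, to $R\Gamma(\Spec R,A)[-1]$. It is glued by Mayer--Vietoris from the purity isomorphisms of the sections, so it depends only on that neighbourhood. It commutes with base change, is additive on disjoint unions, and is unchanged when $P$ is enlarged. It is canonically zero on classes defined on $X_R-P$; this is the residue theorem.

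Consider a shtuka over $R$ whose legs may meet $D$, and let $\Gamma$ be the union of their graphs. Let $P$ be one of $\Gamma$, $u$, $u\cup\Gamma$ (with $u\in D$) or $D\cup\Gamma$, and assume that it is open in $D\cup\Gamma$. Let $P_0$ be the part of $D$ contained in $P$. The Frobenius of $R$ acts trivially on the \'etale site, so we obtain an automorphism
\begin{equation}\label{gerbe}
\begin{split}
 \Res_{P_0}\mu(\cE)=\Res_P\mu(\cE)&\xrightarrow{\ \varphi\ }\Res_P\mu({}^\tau\cE)\\
 &=\Fr^*\Res_{P_0}\mu(\cE)=\Res_{P_0}\mu(\cE).
\end{split}
\end{equation}
An automorphism of a $2$-gerbe is a gerbe. We denote this one by $\fg_P$.

The residue theorem trivializes $\fg_{D\cup\Gamma}$. If no leg meets $u\in D$, then $\fg_u$ is the obstruction to lifting the torsor of level structures at $u$ to the local cover. A $K_u$-level structure trivializes it, because $K_u$ is pro-$p$. If both legs lie in $U$, then $\fg_\Gamma$ is the pullback of the gerbe on the Hecke stack. It is trivialized by the relation
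\[
 \fg_\Gamma+\sum_{u\in D}\fg_u=\fg_{D\cup\Gamma}.
\]
This is the trivialization of \cite{Zh}. Indeed, the gerbe on the stack of bundles used there is the difference between the two trivializations of $\Res_D\mu(\cE)$ given by the residue theorem and by the level structure. For shtukas without legs, the two trivializations of $\fg_D$ differ by the $A$-torsor $[\tG]\to[G]$.

\subsection{Cohomology}
The following facts belong to the construction behind Theorem~\ref{zhao}. See \cite[\S\S3--7, 12]{LaV} and, for covers, \cite[\S14]{LaV} and \cite{Zh}. These references divide by $\Xi$. As $\Xi$ may be taken arbitrarily small, the facts also hold before dividing.

\begin{itemize}
\item[(S1)] The sheaf $\mathcal S_r\boxtimes\mathcal S_{r^\vee}$, untwisted as above, defines sheaves $\cF^{12}$ and $\cF^{21}$ on $\Sht^{12}$ and $\Sht^{21}$. Fusion identifies their direct images with one sheaf $\cF$ on $\Sht$, which is universally locally acyclic (ULA) over $U^2$. The partial Frobenius $\Sht^{12}\to\Sht^{21}$ is a universal homeomorphism, and it pulls $\cF^{21}$ back to $\cF^{12}$. Over the diagonal, the maps $1\to r\otimes r^\vee\to1$ give maps $\delta\to\cF\to\delta$, where $\delta$ is supported on the constant shtukas. Fusion and these two maps come from the local Hecke stack.
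\item[(S2)] Let $\cH$ be the degree zero direct image of $\cF$ on $U^2$, with compact supports. It is a filtered colimit of constructible sheaves $\cH_\alpha$. The tensor product $\mathbb T$ of the spherical Hecke algebras at the places of $U$ acts on it. From (S1) we get $\mathbb T$-linear maps on geometric stalks
\[
 \Phi:\cH(x_1,x_2)\xrightarrow{\sim}\cH(\Fr\,x_1,x_2),\qquad
 \mathscr C\xrightarrow{c}\cH(x,x)\xrightarrow{e}\mathscr C.
\]
They commute with specialization, and with the trace maps which lower the level.
\item[(S3)] (Eichler--Shimura relation.) Suppose that $x_1$ lies over a closed point of degree $d$. Then $\Phi^d$ on $\cH(x_1,x_2)$ is annihilated by a monic polynomial over $\mathbb T$ with invertible constant term.
\end{itemize}

Let $\bar k$ be an algebraic closure of $k$, and let $\mathfrak o=\bar k\otimes_{\overline{\mathbb F}_q}\bar k$. Let $\mathfrak o^+$ be the integral closure of $\mathfrak o$ in an algebraic closure $\Omega$ of its fraction field. The two embeddings $j_1,j_2:\bar k\to\Omega$ define a geometric generic point $\xi$ of $U^2$. A homomorphism $a:\mathfrak o^+\to\bar k$ defines a specialization map $\spe_a:\cH(aj_1,aj_2)\to\cH(\xi)$. Fix $a_0$ with $a_0j_1=a_0j_2={\rm id}$, and write $\spe=\spe_{a_0}$.

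For $w\in W_k$, define $\deg w$ by requiring that $w$ act on $\overline{\mathbb F}_q$ as $\Fr^{\deg w}$. Let $\mathcal W$ be the group of automorphisms $\tilde w$ of $\Omega$ such that
\[
 \tilde wj_1=\Fr^{-\deg w}j_1w,\qquad \tilde wj_2=j_2,
\]
for some $w\in W_k$. It surjects onto $W_k$. It acts on $\cH(\xi)$ by transport of structure followed by $\Phi^{\deg w}$. By (S2),
\begin{equation}\label{spw}
 \tilde w\circ\spe=\spe_{a}\circ\Phi^{\deg w},\qquad a=a_0\tilde w^{-1}.
\end{equation}
Every $a$ with $aj_1=\Fr^{\deg w}w^{-1}$ and $aj_2={\rm id}$ has this form for some $\tilde w$ above $w$. Indeed, $\mathfrak o$ is normal, so ${\rm Aut}(\mathfrak o^+/\mathfrak o)$ is transitive on the primes above a given prime.

The proof of the following lemma adapts arguments of \cite[\S8]{LaV} and of Xue \cite{Xu}.

\begin{lemma}\label{xue}
The map $\spe$ is surjective, and $e$ vanishes on its kernel. For a character $\chi$ of $\mathbb T$, the action of $\mathcal W$ on $\cH(\xi)\otimes_{\mathbb T,\chi}\overline{\mathbb Q}_\ell$ factors through $W_k$. This space is a union of continuous finite dimensional representations of $W_k$.
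\end{lemma}

\begin{proof}
Fix $\alpha$, and write $\Fr_1=\Fr\times{\rm id}$. Let $M_i(\xi)\subset\cH(\xi)$ be the image of $\cH_\alpha(\Fr_1^{-i}\xi)$ under $\Phi^i$. Choose a closed point near which $\cH_\alpha$ is lisse. Apply a specialization map to the relation (S3) at that point. If $n$ is the degree of the polynomial, we find
\[
 M_{nd}\subset\sum_{0\le i<n}\mathbb TM_{id},\qquad M_0\subset\sum_{0<i\le n}\mathbb TM_{id}.
\]
These inclusions hold at every geometric generic point. Hence $M=\sum_{i\in\mathbb Z}\mathbb TM_i$ is generated by finitely many $M_i$. It therefore lies in the $\mathbb T$-span of the image of one $\cH_\beta$.

For $m$ large, $\cH_\beta$ is lisse at the generic point of the curve $\{(\Fr^mx,x)\}$. So $\Phi^mM(\xi)=M(\Fr_1^m\xi)$ lies in the image of any specialization map from that point. Applying $\Phi^{-m}$ shows that $M(\xi)$ lies in the image of $\spe$. This proves surjectivity.

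The image of $M$ in the $\chi$-coinvariants is finite dimensional. It is stable under the Galois group of the generic point and under the partial Frobenius morphisms. The assertions about $\mathcal W$ now follow from Drinfeld's lemma \cite[Lemma~3.2.10]{Xu}, which says that such a continuous action factors through $W_k\times W_k$.

Finally, let $\mathbb D\cF$ be the relative Verdier dual. It commutes with base change, since $\cF$ is ULA. The value of $e(h)$ at a given point is the cup product of $h$ with a compactly supported class $h'$ of $\mathbb D\cF$, obtained from the dual of $\cF\to\delta$. The cup product is a pairing of sheaves on $U^2$ with values in the constant sheaf. Thus $\langle h,h'\rangle=\langle\spe\,h,\spe\,h'\rangle$, which is zero if $\spe\,h=0$.
\end{proof}

We can therefore define
\[
 \mathsf S_{\tilde w}=e\circ\spe^{-1}\circ\tilde w\circ\spe\circ c\ \in{\rm End}(\mathscr C).
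\]
On cusp forms modulo $\Xi$, it induces the excursion operator attached to $r\boxtimes r^\vee$ and $(w,1)$. By the definition of the spaces $\mathfrak H_\sigma$,
\begin{equation}\label{eigen}
 \mathsf S_{\tilde w}=\tr r(\sigma(w))\quad\text{on }\mathfrak H_\sigma.
\end{equation}

\section{Locality of excursion operators}\label{s:local}

Fix $(F,\tG,r)$ with $F=\kappa((t))$ and $q_F=|\kappa|$. Fix also a parahoric model $\cG$ over $\cO_F$, and a principal congruence subgroup $K$ of positive depth. Let
\[
 T=\Spec\bar\kappa[[t_1,t_2]].
\]
For an algebra $R$ over $T$ we write $R^\circ=R[1/t_1t_2]$. Let $C$ be an algebraic closure of $\bar\kappa((t))$, with valuation ring $\cO_C$. The group $W_F$ acts on $C$, and its inertia subgroup is $I_F={\rm Aut}(C/\bar\kappa((t)))$.

A \emph{chart} consists of a globalization with model $\cG$ at $v$, an embedding $\bar k\to C$ over $k$, a level with $K_v=K$ and $D\supsetneq\{v\}$, and a point $b\in[\tG]$. It identifies $T$ with the completion of $(X\times X)_{\bar\kappa}$ at a diagonal point above $v$.

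Given a chart, let $Y\to T$ be the stack of shtukas with level structure along $D-\{v\}$ only. Define $Y^{12}$ and $Y^{21}$ in the same way. We bound the modifications in $Y^{12}$ and $Y^{21}$ by the closures of the supports of the Satake sheaves, and those in $Y$ by the union of the two images of these bounds. Since $\cG$ is parahoric, $Y^{12}$ and $Y^{21}$ are proper over $Y$. Where $t_1t_2\ne0$, the stack $\Sht$ is finite \'etale over $Y$. We again write $\cF$ for the direct image of $\cF$ on this part of $Y$. The closed fiber of $Y$ is denoted by $Y_s$.

\subsection{Formal neighbourhoods}
Let $\cM$ be the following functor on algebras $R$ over $T$ in which $t_1,t_2$ are nilpotent. A point is a local shtuka with the above bounds, together with a Frobenius equivariant trivialization over $R((t))$. Here a local shtuka is a $\cG$-torsor on $R[[t]]$ with a modification, at $t=t_1$ and $t=t_2$, to its pullback by the $q_F$-Frobenius of $R$. We define $\cM^{12}$ and $\cM^{21}$ similarly.

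The reduced ind-scheme $\cM_{\rm red}$ is a closed affine Deligne--Lusztig variety in the ind-projective flag variety of $\cG$. The group $G(F)$ acts on it with finitely many orbits of irreducible components \cite{HV}. Thus
\begin{equation}\label{cocompact}
 \cM(\bar\kappa)=G(F)\cdot Z_0(\bar\kappa)
\end{equation}
for some projective $Z_0\subset\cM_{\rm red}$.

The point $b$ of a chart gives a bundle $\cE_b$ on $X$, trivialized on the formal neighbourhood of $D$. We glue a local shtuka to $\cE_b|_{X-v}$, placing its Frobenius conjugates at the other geometric points above $v$. This defines the uniformization map $\theta_b:\cM\to Y$ of \cite{AH}, and its analogues for $\cM^{12}$ and $\cM^{21}$. We have $\theta_b(gy)=\theta_{bg}(y)$. The local partial Frobenius corresponds to the $(\deg v)$-th iterate of the global one.

\begin{lemma}\label{formal}
Let $Z\subset\cM_{\rm red}$ be a projective closed subscheme.
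\begin{itemize}
\item[(i)] If the level outside $v$ is deep enough, then $\theta_b$ embeds $Z$ in a separated open subscheme of $Y$ of finite type. It identifies the formal completions of $\cM$ and $Y$ along $Z$.
\item[(ii)] Let ${\rm Spf}\,B$ be a small affine open subset of this completion. The pullback of $\cF$ to $\Spec B^\circ$ is canonically independent of the chart.
\end{itemize}
The same holds for $\cM^{12}$ and $\cM^{21}$. The identifications in \emph{(ii)} are functorial in $B$ and respect the morphisms of \emph{(S1)}.
\end{lemma}

\begin{proof}
A quasi-compact open substack of $Y$ becomes a separated scheme at deep level \cite{LaV,AH}. Two points of $Z$ with isomorphic images differ by an automorphism of $\cE_b|_{X-v}$ which respects the level structure. Its pole at $v$ is bounded in terms of $Z$. There are finitely many such automorphisms, and only the identity remains at deep level.

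Now consider a shtuka over $R$ whose legs are nilpotently close to $v$. Suppose that it is identified with $\cE_b$ outside $v$ modulo an ideal $J$ of square zero. The Frobenius of $R$ factors through $R/J$, so ${}^\tau\cE$ is identified with $\cE_b$ outside $v$. Transport by $\varphi$ gives the unique Frobenius equivariant lift of the given identification. Thus $\theta_b$ is formally \'etale, and (i) follows.

The ring $B$ is complete, so it carries a local shtuka which does not depend on the chart. Over $B^\circ$, this local shtuka determines the maps to the local Hecke stacks over $F$, hence the twisted Satake sheaves. It also determines the cover of level $K$ and the trivialization of $\fg_v$ on that cover. By \eqref{gerbe}, it determines the gerbe $\fg_{v\cup\Gamma}$ on all of $\Spec B$, together with its decomposition $\fg_v+\fg_\Gamma$ over $B^\circ$. If $\deg v>1$, then $\varphi$ identifies the successive discs above $v$, and \eqref{gerbe} reduces to the same formula on one disc with the $q_F$-Frobenius.

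The only other ingredient of $\cF$ is the trivialization of $\fg_{v\cup\Gamma}$ given by the residue theorem and the level structure outside $v$. This trivialization is defined on all of $Y$, including the locus where the legs meet $v$. So the trivializations coming from two charts differ by an $A$-torsor on $\Spec B$. As $B$ is henselian along $Z$, it suffices to trivialize this torsor canonically on $Z$.

On $Z$ both legs are at $v$, and the shtuka is identified with the constant shtuka $\cE_b$ outside $v$. The trivialization over the punctured disc, which is part of a point of $\cM$, trivializes $\fg_{v\cup\Gamma}$ without reference to a chart. The difference between this trivialization and that of a chart can be computed on the constant shtuka $\cE_b$. By \S\ref{ss:gerbe}, it is the fiber of $[\tG]\to[G]$ containing $b$, and the point $b$ trivializes it. This proves (ii).

Fusion and the maps $\delta\to\cF\to\delta$ come from the local Hecke stack, so they are respected. On $Y^{12}$, the automorphism \eqref{gerbe} is a composite of two isomorphisms, one for each modification. The partial Frobenius reverses their order. The resulting identification of gerbes depends only on the local shtuka, and it is defined also where the legs meet $v$. What remains is an equality between two isomorphisms of $A$-torsors, which may be checked on $Z$. There it holds because the partial Frobenius is the identity on $\cE_b|_{X-v}$.
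\end{proof}

\subsection{Local cohomology}
Let $R$ be a strictly henselian local ring with a local morphism $\Spec R\to T$ and with residue field $\bar\kappa$. Let $i:Y_s\to Y_R$ and $j:Y_{R^\circ}\to Y_R$ be the inclusions. Put
\[
 \Psi_R\cF=i^*Rj_*\cF,\qquad \bH(R)=\varinjlim_Z H^0_Z(Y_s,\Psi_R\cF).
\]
For each $Z$ we use a chart as in Lemma~\ref{formal}(i). The $\ell$-adic cohomology is defined as follows. We choose integral models of the two Satake sheaves over $F$, take the derived limit over their torsion quotients, and extend scalars to $\overline{\mathbb Q}_\ell$.

The space $\bH(R)$ does not depend on the charts. Indeed, $\Spec B\to Y$ is a regular morphism, by excellence. By Popescu's theorem and smooth base change, pullback along it commutes with $Rj_*$ and with local cohomology along $Z$. So the cohomology with supports in $Z\cap{\rm Spf}\,B$ can be computed on $\Spec B\times_T\Spec R$, functorially in $B$. Lemma~\ref{formal} and \v Cech descent give the claim.

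Let $R^{(m)}$ be the ring $R$, with $t_1$ replaced by $t_1^{q_F^m}$ in its structure over $T$. Let $\Delta$ be the ring $\cO_C$ with $t_1=t_2=t$. The space $\bH(R)$ is functorial in $R$. By (S1) and proper base change, we have maps
\[
 \Phi_F:\bH(R)\xrightarrow{\sim}\bH(R^{(1)}),\qquad
 C_c(\tG(F)/K)\xrightarrow{c}\bH(\Delta)\xrightarrow{e}C_c(\tG(F)/K).
\]
For $c$ and $e$ we use that the constant local shtukas of level $K$ in $\cM$ form the set $G(F)/K$. The stalk of $\delta$ at $g$ is the line attached to the fiber of $\tG(F)$ over $g$. All three maps are independent of the charts, by the last assertion of Lemma~\ref{formal}.

A chart also defines a map
\[
 \Theta_b:\bH(R)\to H^0(\Spec R^\circ,\cH),
\]
functorial in $R$. To construct it, deepen the level and compactify over $T$ an open neighbourhood of $Z$. Call the result $\overline Y$, and extend $\cF$ by zero. Since $Z$ is closed in $\overline Y$, proper base change gives
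\[
 H^0_Z(Y_s,\Psi_R\cF)\to H^0(\overline Y_s,\Psi_R\cF)=H^0(\overline Y_{R^\circ},\cF)\to H^0(\Spec R^\circ,\cH).
\]
We then take the trace to the original level.

The local and global operations are induced by the same maps of sheaves. Hence
\begin{equation}\label{theta}
 \Theta_b\Phi_F=\Phi^{\deg v}\Theta_b,\qquad \Theta_b\,c=c\,P_b,\qquad e\,\Theta_b=P_b\,e.
\end{equation}
Here $P_bf=\sum_{g\in G(F)/K}f(g)\delta_{bg}$, and $\delta_b\in\mathscr C$ is the genuine delta function at $b$.

\subsection{Constancy}
Let $R_N=\bar\kappa[[t_2,t_1/t_2^N]]$. These rings form an increasing sequence. Let $R_N^+$ be the integral closure of $R_N$ in an algebraic closure of the fraction field of their union.

\begin{lemma}\label{constancy}
There is an $N$ with the following property. Every local $\bar\kappa$-homomorphism $a:R_N^+\to\cO_C$ with $a(t_1t_2)\ne0$ induces an isomorphism $\bH(R_N^+)\to\bH(\cO_C)$, where $\cO_C$ lies over $T$ via $a$.
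\end{lemma}

\begin{proof}
Let $\overline\cF$ be the reduction of the integral model of $\cF$ modulo the maximal ideal of the coefficient ring. Call $y\in\cM(\bar\kappa)$ \emph{good} for $N$ if, for every $a$, the map
\[
 \Psi_{R_N^+}\overline\cF\to\Psi_{\cO_C}\overline\cF
\]
is an isomorphism on the spectrum of the local ring of $Y_s$ at $\theta_b(y)$. By d\'evissage, it suffices to find an $N$ for which every $y$ is good.

Goodness can be tested after completion. By Lemma~\ref{formal} and regular base change, it does not depend on the chart. Since $\theta_b(gy)=\theta_{bg}(y)$, it is invariant under $G(F)$. By \eqref{cocompact}, we need only treat the points of $Z_0$. So we may replace $Y$ by one separated scheme of finite type over $T$.

A non-zero element of $R_N$ becomes a monomial times a unit in $R_{N'}$, for $N'$ large. So $\bigcup R_N$ is a henselian valuation ring. It follows that $V=\bigcup R_N^+$ is an absolutely integrally closed valuation ring, with fraction field $V^\circ$.

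Over such a ring, every constructible complex on the generic fiber extends to a ULA complex \cite[Theorem~1.7]{HS}. Moreover, the categories of constructible complexes and of ULA complexes, with finite coefficients, commute with filtered colimits of base rings \cite[\S\S2--3]{HS}. Hence, for $N$ large, $\overline\cF$ extends from $Y_{(R_N^+)^\circ}$ to a ULA complex $\mathcal K$ on $Y_{R_N^+}$.

Let $R$ be $R_N^+$ or $\cO_C$. Then $\Spec R^\circ$ is normal and integral, with algebraically closed function field. It is therefore acyclic for constant coefficients. Local acyclicity now gives $\Psi_R\overline\cF=\mathcal K|_{Y_s}$ for both rings, compatibly with $a$.
\end{proof}

Fix such an $N$. Fix $\bar\kappa$-embeddings $\iota_1,\iota_2:\cO_C\to R_N^+$ which extend the continuous maps $t\mapsto t_1$ and $t\mapsto t_2$. Let $\Fr_F$ be the $q_F$-th power map of $C$.

\begin{lemma}\label{points}
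Suppose that $w\in W_F$ acts on $\bar\kappa$ as $\Fr_F^m$, with $q_F^m>N$. There is a local homomorphism $a_w:R_N^+\to\Delta^{(m)}$ over $T$ with $a_w\iota_1=\Fr_F^mw^{-1}$ and $a_w\iota_2={\rm id}$.
\end{lemma}

\begin{proof}
The substitution $t_1\mapsto t^{q_F^m}$, $t_2\mapsto t$ is defined on $R_N$, and it extends to $R_N^+$. Any extension satisfies the two equations up to an element of $I_F\times I_F$. So it suffices to show that ${\rm Aut}(R_N^+/R_N)\to I_F\times I_F$ is surjective.

Let $\bar\kappa((u))$ be a Galois extension of $\bar\kappa((t))$ of degree $d$. Then $\bar\kappa((u_2))((u_1))$ has degree $d^2$ over $\bar\kappa((t_2))((t_1))$, and the latter field contains $R_N$. The two copies of the extension therefore generate an extension of degree $d^2$ of the fraction field of $R_N$. This gives surjectivity.
\end{proof}

\subsection{The Bernstein center}

\begin{theorem}\label{center}
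For $w\in W_F$ there is a unique element $\fz_{r,w}$ of the genuine Bernstein center of $\tG(F)$ with the following property. For every globalization, every embedding $\bar k\to C$ and every level, there is a $\tilde w\in\mathcal W$ above $w$ such that $\mathsf S_{\tilde w}=\fz_{r,w}$ on $\mathscr C$.
\end{theorem}

\begin{proof}
Write $w=w_2^{-1}w_1$, where $w_i$ satisfies the hypothesis of Lemma~\ref{points} with exponent $m_i$. By Lemma~\ref{constancy}, we have isomorphisms
\[
 \bH(\Delta)\xrightarrow{\Phi_F^{m_1}}\bH(\Delta^{(m_1)})\xleftarrow{a_{w_1}}\bH(R_N^+)
 \xrightarrow{a_{w_2}}\bH(\Delta^{(m_2)})\xleftarrow{\Phi_F^{m_2}}\bH(\Delta).
\]
Let $1_K$ be the genuine function supported on $AK$ and equal to $1$ on $K$. Start with $c(1_K)$ on the left. Let $h$ and $h'$ be the corresponding elements of the middle and right terms. Put $z=e(h')\in C_c(\tG(F)/K)$. This function does not depend on a chart.

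Now take any chart. Embed $\mathfrak o^+$ in $(R_N^+)^\circ$ so that $j_i$ is the restriction of $\iota_i$. The restriction of $a_{w_i}$ to $\mathfrak o^+$ is then $a_0\tilde w_i^{-1}$ for some $\tilde w_i\in\mathcal W$ above $w_i$. These lifts do not depend on $b$.

The generic value of the section $\Theta_bh$ is the specialization of its value at $a_{w_1}$, and also of its value at $a_{w_2}$. By \eqref{spw} and \eqref{theta}, this says that
\[
 \tilde w_1\,\spe\,c(\delta_b)=\tilde w_2\,\spe\,\Theta_bh'.
\]
Setting $\tilde w=\tilde w_2^{-1}\tilde w_1$, we get
\[
 \mathsf S_{\tilde w}\delta_b=e\,\Theta_bh'=P_bz\qquad\text{for all }b.
\]
Since $\delta_{bg}=\delta_b$ for $g\in K$, we may average $z$ on the left over $K$. So $\mathsf S_{\tilde w}$ is the Hecke operator defined by $z$, in every globalization.

By \eqref{eigen}, this operator acts on the $K$-invariants of each $\mathfrak H_\sigma$ by the scalar $\tr r(\sigma(w))$. Lemma~\ref{poincare}(i) shows that it is central, that it is independent of all choices, and that it is compatible with shrinking $K$. We obtain an element $\fz_{r,w}$ of the Bernstein center, characterized by its action on cusp forms. Levels with $v\notin D$ or $D=\{v\}$ are reached from deeper levels by trace maps, which are surjective on $\mathscr C$.
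\end{proof}

\section{Local parameters}\label{s:param}

\subsection{Parabolic induction}
The Bernstein center acts by a scalar on an irreducible representation, and on any representation induced from one. Suppose that $(F,\tG)$ is unramified and that $\pi$ is spherical. Then
\begin{equation}\label{spherical}
 \fz_{r,w}(\pi)=\tr r(\phi_\pi(w)).
\end{equation}
Indeed, the right side is the Satake transform of a spherical Hecke operator. By Theorem~\ref{zhao} and \eqref{eigen}, this operator agrees with $\fz_{r,w}$ on the cusp forms which are spherical at $v$. Now apply Lemma~\ref{poincare}(i).

\begin{proposition}\label{eis}
Let $\tG$ and $r$ be defined over $k$, and let $P=MN$ be a parabolic subgroup, possibly $G$ itself. Let $\Pi$ be a cuspidal representation of $\tM(\mathbb A_k)$ with parameter $\sigma$. For every place $v$ and every $w\in W_{k_v}$,
\[
 \fz_{r_v,w}({\rm I}_P(\Pi_v))=\tr r(\sigma(w)).
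\]
\end{proposition}

\begin{proof}
Both sides vary holomorphically when $\Pi$ is twisted by a global unramified character. We may therefore assume that the Eisenstein series attached to the contragredient of $\Pi$ converge and are not all zero \cite[II.1.5, II.1.7]{MW}. Pairing with them gives a non-zero equivariant map $C_c^\infty([\tG])\to{\rm I}_P(\Pi)$. At a suitable level, composition with a linear form gives a $\mathbb T$-eigenfunctional $\lambda$ on $\mathscr C$, and there is an $f\in\mathscr C$ with $\lambda(f)=1$.

By Lemma~\ref{xue},
\[
 g(w)=\lambda(\mathsf S_{\tilde w}f)-\tr r(\sigma(w))
\]
is a matrix coefficient of a continuous finite dimensional representation of $W_k$. If $w$ lies in a local Weil group at a place $u$, Theorem~\ref{center} gives
\[
 \lambda(\mathsf S_{\tilde w}f)=\fz_{r_u,w}({\rm I}_P(\Pi_u)).
\]
So it suffices to prove that $g=0$. By \eqref{spherical}, $g$ vanishes on all Frobenius elements at the places of $U$.

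Decompose the finite dimensional representation according to the $\ell$-adic absolute values of the eigenvalues of an element of degree one. The summands are characterized by rates of growth under the positive and negative powers of that element. They are therefore stable under the compact normal subgroup of elements of degree zero. Each summand extends to the Galois group after an unramified twist. Thus
\[
 g(w)=\sum_ic_i^{\deg w}g_i(w),
\]
where the $|c_i|_\ell$ are distinct and the $g_i$ are continuous on ${\rm Gal}(\bar k/k)$.

By Chebotarev's theorem, every element of the Galois group is a limit of Frobenius elements whose degrees tend to infinity. So the $g_i$ for which $|c_i|_\ell$ is largest vanishes. By induction, they all vanish.
\end{proof}

\begin{theorem}\label{param}
There is a unique way to attach to each $(F,\tG,r)$, and each irreducible representation $\pi$ of $\tG(F)$, a semisimple smooth representation $\phi(\pi,r)$ of $W_F$ such that:
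\begin{itemize}
\item[(i)] $\phi(\pi,r)$ is compatible with isomorphisms of the data;
\item[(ii)] if $\pi$ is a subquotient of ${\rm I}_P(\pi_M)$, then $\phi(\pi,r)=\phi(\pi_M,r|_{{}^L\tM})$;
\item[(iii)] if $\Pi$ is cuspidal with parameter $\sigma$, then at every place $v$
\[
 \phi(\Pi_v,r_v)=(r\circ\sigma|_{W_{k_v}})^{\rm ss}.
\]
\end{itemize}
This assignment respects direct sums and tensor products in $r$, twists of $r$ by Galois characters, and unramified twists of $\pi$. For spherical $\pi$ it gives $r\circ\phi_\pi$.
\end{theorem}

\begin{proof}
Let $(M,\pi_M)$ be the supercuspidal support of $\pi$. By Lemmas~\ref{glob} and~\ref{poincare}, $\pi_M$ is a component of a cuspidal representation, with parameter $\sigma$, say. Properties (i)--(iii) force $\phi(\pi,r)=(r\circ\sigma|_{W_F})^{\rm ss}$, and we take this as the definition.

By Proposition~\ref{eis}, the character of this representation is $w\mapsto\fz_{r,w}(\pi)$. It is therefore independent of the choices, and (i) and (ii) hold. Property (iii) is the case $P=G$ of the same proposition. The last assertions follow from the definition and from \eqref{spherical}.
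\end{proof}

\subsection{Tempered representations}
Write $S_d=\bigoplus_{i=0}^{d-1}|\cdot|^{(d-1)/2-i}$.

\begin{theorem}\label{tempered}
If $\pi$ is tempered, then $\phi(\pi,r)=\bigoplus_i\rho_i\otimes S_{d_i}$ with each $\rho_i$ irreducible and unitary. Thus $\phi(\pi,r)$ is the semisimplification of a unique tempered Weil--Deligne representation.
\end{theorem}

\begin{proof}
Take a globalization, and a place $u\ne v$ where $\tG$ and $r$ are unramified. Let $\pi'$ be a spherical constituent of a unitary principal series at $u$. Put $V=\{v,u\}$. Choose a compact open subgroup $K$ of $\tG_V$, hyperspecial at $u$, which fixes a non-zero vector of $\pi\otimes\pi'$.

Let $z_1,\dots,z_m$ consist of the idempotent of the Bernstein component of $\pi$, generators of the coordinate ring of that component, and generators of the spherical Hecke algebra at $u$. Let $\lambda_i$ be their values on $\pi\otimes\pi'$. This representation is weakly contained in $L^2(\tG_V)$. So for each $\eta>0$ there is a compactly supported right $K$-invariant function $f$ with
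\[
 \sum_i\|(z_i-\lambda_i)f\|^2<\eta\|f\|^2.
\]
Lemma~\ref{poincare} gives a cusp form which satisfies the same inequality. Hence some cuspidal $\Pi$, spherical at $u$, satisfies $\sum_i|z_i(\Pi)-\lambda_i|^2<\eta$.

Let $\eta$ tend to zero. We obtain cuspidal representations $\Pi_n$, with parameters $\sigma_n$, whose Satake parameters at $u$ tend to that of $\pi'$. Let $(M,\pi_M)$ be the supercuspidal support of $\pi$. After passing to a subsequence, $\Pi_{n,v}$ has support $(M,\pi_M\chi_n)$, where the $\chi_n$ are unramified and tend to $1$.

By L.~Lafforgue \cite[Th\'eor\`eme~VII.6]{LaL}, each irreducible constituent of $r\circ\sigma_n$ is pure of some real weight. These weights can be read at $u$, so they tend to zero. By Deligne \cite[1.8.4]{De80}, the monodromy filtration of a pure sheaf at $v$ is its weight filtration. Theorem~\ref{param}(iii) then gives
\[
 \phi(\Pi_{n,v},r)=\bigoplus_i\rho_{n,i}|\cdot|^{s_{n,i}}\otimes S_{d_{n,i}},
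\]
where the $\rho_{n,i}$ are irreducible and unitary, and the real numbers $s_{n,i}$ tend to zero.

By Theorem~\ref{param}, the irreducible constituents of the left side are those of $\phi(\pi,r)$, twisted by unramified characters which tend to $1$. There are only finitely many ways to group them into segments. One grouping occurs for infinitely many $n$, and its limit is the required decomposition. For uniqueness, remove successively the segment containing a constituent of largest exponent.
\end{proof}

\section{Local factors over function fields}\label{s:main}

\subsection{Main theorem}
Let $\mathfrak c(p)$ be the class of tuples $(F,\tG,\pi,r,\psi)$. Here $F$ is a local field of characteristic $p$, $\tG$ is a cover over $F$, $\pi$ is an irreducible genuine representation of $\tG(F)$, $r$ is a representation of ${}^L\tG$, and $\psi$ is a non-trivial character of $F$. For $r$ irreducible and $\nu\in X^*_F(G)\otimes\mathbb C$, let $\langle\nu,r\rangle$ be the weight by which $\nu$ acts on $r$.

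\begin{theorem}\label{main}
There is a unique system of rational functions $\gamma(s,\pi,r,\psi)$, $L(s,\pi,r)$ and $\varepsilon(s,\pi,r,\psi)$ of $q_F^{-s}$ on $\mathfrak c(p)$ with the following properties. We write $n=\dim r$.
\begin{enumerate}
\item[(i)] \emph{(Naturality).} Isomorphic tuples have the same factors.
\item[(ii)] \emph{(Unramified factors).} If $\tG$ is unramified and $\pi$ is spherical, then $\gamma(s,\pi,r,\psi)=\gamma(s,r\circ\phi_\pi,\psi)$.
\item[(iii)] \emph{(Multiplicativity).} The $\gamma$-factor takes direct sums in $r$ to products. If $\pi$ is a subquotient of ${\rm I}_P(\pi_M)$, then
\[
 \gamma(s,\pi,r,\psi)=\gamma(s,\pi_M,r|_{{}^L\tM},\psi).
\]
\item[(iv)] \emph{(Dependence on $\psi$).} There is a character $\omega=\omega_{\pi,r}$ of $F^\times$ such that, with $\psi^a(x)=\psi(ax)$,
\[
 \gamma(s,\pi,r,\psi^a)=\omega(a)|a|^{n(s-1/2)}\gamma(s,\pi,r,\psi).
\]
\item[(v)] \emph{(Stability).} For every sufficiently ramified character $\chi$ of finite order,
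\[
 \gamma(s,\pi,r\otimes\chi,\psi)=\gamma(s,\omega\chi,\psi)\,\gamma(s,\chi,\psi)^{n-1}.
\]
\item[(vi)] \emph{(Functional equation).} Let $\tG$ and $r$ be defined over a function field $k$. Let $\Pi$ be a cuspidal representation of $\tG(\mathbb A_k)$, and $\psi$ a non-trivial character of $k\backslash\mathbb A_k$. If all data are unramified outside the finite set $S$, then
\[
 L^S(s,\Pi,r)=\prod_{v\in S}\gamma(s,\Pi_v,r_v,\psi_v)\,L^S(1-s,\Pi,r^\vee).
\]
\item[(vii)] \emph{(Tempered $L$-functions).} If $\pi$ is tempered, then $L(s,\pi,r)^{-1}$ is the polynomial in $q_F^{-s}$ with constant term $1$ which has the same zeros as $\gamma(s,\pi,r,\psi)$, with multiplicity. It does not vanish for $\Re(s)>0$.
\item[(viii)] \emph{($\varepsilon$-factors).} The factor $\varepsilon(s,\pi,r,\psi)$ is a monomial in $q_F^{-s}$, and
\[
 \gamma(s,\pi,r,\psi)=\varepsilon(s,\pi,r,\psi)\,\frac{L(1-s,\pi,r^\vee)}{L(s,\pi,r)}.
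\]
\item[(ix)] \emph{(Unramified twists).} For $r$ irreducible, replacing $\pi$ by $\pi\otimes|\nu|$ replaces $s$ by $s+\langle\nu,r\rangle$ in all three factors.
\item[(x)] \emph{(Langlands classification).} Let $\pi$ be the Langlands quotient of ${\rm I}_P(\pi_M\otimes|\nu|)$, with $\pi_M$ tempered. Let $r_j$ be the irreducible constituents of $r|_{{}^L\tM}$. Then
\[
 L(s,\pi,r)=\prod_jL(s+\langle\nu,r_j\rangle,\pi_M,r_j),
\]
and the same formula holds for $\varepsilon$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{main}}
We define
\[
 \gamma(s,\pi,r,\psi)=\gamma(s,\phi(\pi,r),\psi),
\]
where the right side is the factor of Deligne and Langlands. Properties (i)--(iii) follow from Theorem~\ref{param}. Properties (iv) and (v) hold with $\omega=\det\phi(\pi,r)$, the second by \cite[Lemme~4.16]{De73}.

The $\gamma$-factor of a Weil--Deligne representation depends only on its semisimplification. By Theorem~\ref{param}(iii), Property (vi) is therefore Grothendieck's functional equation for $r\circ\sigma$, combined with Laumon's product formula \cite{Lau}.

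For tempered $\pi$, let $L$ and $\varepsilon$ be the factors of the Weil--Deligne representation of Theorem~\ref{tempered}. Then
\[
 L(s,\pi,r)=\prod_iL\bigl(s+\tfrac{d_i-1}{2},\rho_i\bigr).
\]
Its poles lie in $\Re(s)\le0$, while those of $L(1-s,\pi,r^\vee)$ lie in $\Re(s)\ge1$. By construction, $\phi(\pi,r^\vee)$ is the dual of $\phi(\pi,r)$. So (viii) holds with no cancellation in the quotient, and (vii) follows. For general $\pi$ we take (x) as the definition. Theorem~\ref{param} then gives (viii) and (ix). This proves existence.

For uniqueness we use Deligne's twisting argument \cite{De73}. Let $\gamma'$ be a second system, with characters $\omega'$. By (iii) we may assume that $\pi$ is supercuspidal. By (i) and Lemmas~\ref{glob} and~\ref{poincare}, we may assume that $\pi=\Pi_v$ for a cuspidal $\P i$. Let $S_0\ni v$ be a finite set outside which $\tG$, $\Pi$ and $r$ are unramified. By (ii) and (vi),
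\begin{equation}\label{ratio}
 \prod_{u\in S_0}\frac{\gamma'(s,\Pi_u,r_u,\psi_u)}{\gamma(s,\Pi_u,r_u,\psi_u)}=1
\end{equation}
for every global $\psi$. Replacing $\psi$ by $\psi^a$ gives $\prod_{u\in S_0}(\omega'_u/\omega_u)(a)=1$ for all $a\in k^\times$. By weak approximation, $\omega'_u=\omega_u$ for every $u\in S_0$.

Choose an id\`ele class character $\chi$ of finite order which is unramified outside $S_0$, trivial at $v$, and highly ramified at the other places of $S_0$. To obtain one, extend a character of $\prod_u\cO_u^\times/\mathbb F_q^\times$, and correct it by a character of the degree. Now apply \eqref{ratio} to $r\otimes\chi$. By (v), the terms with $u\ne v$ are equal to $1$. Hence $\gamma'=\gamma$ for $(\pi,r,\psi_v)$, and by (iv) for every additive character. Finally, (vii), (viii) and (x) determine $L$ and $\varepsilon$ from $\gamma$. \qed

\begin{remark}
Let $A=1$, let $\pi$ be generic, and let $r$ be a Langlands-Shahidi representation. Then these are the factors of \cite[Theorem~5.1]{Lo}. For supercuspidal $\pi$, the equality of $\gamma$-factors follows from \cite[Lemma~3.1 and Proposition~5.6]{Lo} and Theorem~\ref{param}(iii). Multiplicativity gives the general case. In both systems, $L$ and $\varepsilon$ are obtained from $\gamma$ by the same rules.
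\end{remark}

\subsection{The Riemann Hypothesis}
We say that a cuspidal $\Pi$ satisfies the Ramanujan Conjecture if all its components are tempered and its Satake parameters are bounded. The next result extends \cite[Theorem~5.7]{Lo} to every cover and every $r$.

\begin{theorem}
Let $\Pi$ be a genuine cuspidal representation of $\tG(\mathbb A_k)$ which satisfies the Ramanujan Conjecture. Let $r$ be a representation of ${}^L\tG$ of dimension $n$. There is an automorphic representation $\mathcal T$ of ${\rm GL}_n(\mathbb A_k)$, an isobaric sum of unitary cuspidal representations, whose $\gamma$-, $L$- and $\varepsilon$-factors agree with those of $(\Pi,r)$ at every place. Hence $L(s,\Pi,r)=\prod_vL(s,\Pi_v,r_v)$ is rational and satisfies
\[
 L(s,\Pi,r)=\prod_v\varepsilon(s,\Pi_v,r_v,\psi_v)\,L(1-s,\Pi,r^\vee).
\]
All its zeros have real part $1/2$.
\end{theorem}

\begin{proof}
The irreducible constituents of $r\circ\sigma$ are pure. Their weights are zero, since the Satake parameters are bounded. By \cite{LaL}, they correspond to unitary cuspidal representations of general linear groups, with the same local factors at every place. Let $\mathcal T$ be the isobaric sum of these representations.

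At each place $v$, the Weil--Deligne representation of $r\circ\sigma$ is tempered, by \cite[1.8.4]{De80}. Its semisimplification is $\phi(\Pi_v,r_v)$, by Theorem~\ref{param}. It is therefore the representation of Theorem~\ref{tempered}, and all local factors agree. The remaining assertions hold for $L(s,\mathcal T)$ by \cite{LaL,De80}.
\end{proof}

\begin{thebibliography}{GGM}

\bibitem[AH]{AH} E. Arasteh Rad and U. Hartl, \emph{Uniformizing the moduli stacks of global $G$-shtukas}, Int. Math. Res. Not. (2021).

\bibitem[BJ]{BaJa} D. Ban and C. Jantzen, \emph{The Langlands quotient theorem for finite central extensions of $p$-adic groups}, Glas. Mat. \textbf{48} (2013).

\bibitem[BD]{BeDe} J. Bernstein, \emph{Le ``centre'' de Bernstein} (r\'edig\'e par P. Deligne), in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

\bibitem[D1]{De73} P. Deligne, \emph{Les constantes des \'equations fonctionnelles des fonctions $L$}, Lecture Notes in Math. \textbf{349}, Springer, 1973.

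\bibitem[D2]{De80} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980).

\bibitem[GGM]{GGM} O. Gabber, P. Gille and L. Moret-Bailly, \emph{Fibr\'es principaux sur les corps valu\'es hens\'eliens}, Algebr. Geom. \textbf{1} (2014).

\bibitem[GHS]{GHS} W. T. Gan, M. Harris and W. Sawin, \emph{Local parameters of supercuspidal representations}, with an appendix by R. Beuzart-Plessis, arXiv:2109.07737.

\bibitem[GaL]{GaLo} W. T. Gan and L. Lomel\'i, \emph{Globalization of supercuspidal representations over function fields and applications}, J. Eur. Math. Soc. \textbf{20} (2018).

\bibitem[Gao]{Gao} F. Gao, \emph{The Langlands-Shahidi $L$-functions for Brylinski-Deligne extensions}, Amer. J. Math. \textbf{140} (2018).

\bibitem[GSS]{GSS} F. Gao, F. Shahidi and D. Szpruch, \emph{Local coefficients and gamma factors for principal series of covering groups}, arXiv:1902.02686.

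\bibitem[GeL]{GeLa} A. Genestier and V. Lafforgue, \emph{Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.

\bibitem[HV]{HV} P. Hamacher and E. Viehmann, \emph{Finiteness properties of affine Deligne-Lusztig varieties}, Doc. Math. \textbf{25} (2020).

\bibitem[HS]{HS} D. Hansen and P. Scholze, \emph{Relative perversity}, Comm. Amer. Math. Soc. \textbf{3} (2023).

\bibitem[Ka]{Ka} E. Kaplan, \emph{Doubling constructions: the complete $L$-function for coverings of the symplectic group}, arXiv:2001.08186.

\bibitem[LL]{LaL} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. \textbf{147} (2002).

\bibitem[VL]{LaV} V. Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. \textbf{31} (2018), 719--891.

\bibitem[Lau]{Lau} G. Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES \textbf{65} (1987).

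\bibitem[LH]{LH} S. D. Li-Huerta, \emph{Local-global compatibility over function fields}, arXiv:2301.09711.

\bibitem[Lo]{Lo} L. A. Lomel\'i, \emph{The Langlands-Shahidi method over function fields}, arXiv:1507.03625.

\bibitem[MW]{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem[OA]{OA} OpenAI, \emph{Ramanujan-Arthur decompositions of cuspidal functions at full finite level} and \emph{Temperedness at ramified places for globally generic exceptional groups}, preprints, github.com/openai/math, 2026.

\bibitem[Sh]{Sh} F. Shahidi, \emph{A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. \textbf{132} (1990).

\bibitem[Sz]{Sz} D. Szpruch, \emph{The Langlands-Shahidi method for the metaplectic group and applications}, thesis, arXiv:1004.3516.

\bibitem[We]{We} M. H. Weissman, \emph{$L$-groups and parameters for covering groups}, Ast\'erisque \textbf{398} (2018).

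\bibitem[Xu]{Xu} C. Xue, \emph{Finiteness properties of cohomology groups of stacks of shtukas as modules over Hecke algebras, and applications}, \'Epijournal G\'eom. Alg\'ebrique \textbf{4} (2020); see also \emph{Smoothness of cohomology sheaves of stacks of shtukas}, arXiv:2012.12833.

\bibitem[Zh]{Zh} Y. Zhao, \emph{Spectral decomposition of genuine cusp forms over global function fields}, Compos. Math. \textbf{160} (2024), 1194--1260; corrected version, arXiv:2302.13023.

\end{thebibliography}

\end{document}
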